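\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\title{Spectral independence, the uniform spectral gap, and rapid mixing of commuting quantum Gibbs samplers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a logarithmic Sobolev inequality, with a constant independent of the number of sites $n$, for Gibbs states of commuting local Hamiltonians that satisfy a noncommutative form of spectral independence. No geometry is assumed beyond bounded degree, and the interactions need not be Pauli operators or two-body. This has the following consequences for the Davies dynamics.
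\begin{itemize}
\item If the Davies generators of all subregions have a common spectral gap, then the full generator satisfies a size-independent log-Sobolev inequality and mixes in time $O(\log n)$. This extends to all commuting Hamiltonians the implication from spectral gap to log-Sobolev inequality in the Stroock--Zegarlinski theorem. Size-independent entropy decay had been deduced from a gap only in one dimension [Kochanowski et al., 2024].
\item For stabilizer Hamiltonians, including quantum LDPC codes, the same conclusions hold whenever the classical Glauber dynamics on Pauli errors is gapped under all pinnings. The known comparison with this chain gives mixing time $O(n)$ [Artymowicz, 2026].
\item For the ferromagnetic Ising Hamiltonian on any graph of maximum degree $\Delta$, the same conclusions hold throughout the uniqueness regime $(\Delta-1)\tanh\beta<1$.
\end{itemize}
\end{abstract}

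\section{Introduction}

Let $V$ be a set of $n$ sites, each carrying a copy of $\mathbb C^d$. For $R\subseteq V$, let $\mc M_R$ be the algebra of operators supported on $R$, and write $\mc M=\mc M_V$. A \emph{commuting Hamiltonian} is a sum $H=\sum_j h_j$ of pairwise commuting Hermitian terms $h_j\in\mc M_{R_j}$, with $R_j\neq\emptyset$. Its locality $\ell$ and strength $J$ are defined by
\[
B_v=\{v\}\cup\bigcup_{j:\,v\in R_j}R_j,\qquad \ell=\max_v|B_v|,\qquad J=\max_v\sum_{j:\,v\in R_j}\|h_j\|_\infty .
\]
We think of $d,\ell,J$ as fixed and of $n$ as large. Here are three families of examples.
\begin{itemize}
\item The Ising model. The sites are qubits on the vertices of a graph, and $H=-\sum_{u\sim v}Z_uZ_v-\sum_v a_vZ_v$.
\item Stabilizer Hamiltonians. The sites are qubits and $H=-\sum_jJ_jg_j$, where the $g_j$ are commuting Hermitian Pauli strings and the $J_j$ are nonzero reals. Quantum LDPC codes are of this form, and their interaction graphs are often expanders.
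\item Quantum double and string-net models. Their terms are commuting projections which in general are neither Pauli operators nor two-body.
\end{itemize}

The Gibbs state at inverse temperature $\beta\ge0$ is $\sigma=e^{-\beta H}/\tr e^{-\beta H}$. Throughout, we write
\[
\kappa=\log d+2\beta J,
\]
so that $\sigma\ge e^{-\kappa n}$.

The standard model of thermalization, and the basic Gibbs sampler for commuting Hamiltonians, is the \emph{Davies dynamics} \cite{Dav74,KB16}. Fix a continuous rate function $\nu>0$ with $\nu(\omega)=e^{\beta\omega}\nu(-\omega)$. A Hermitian operator $S$ decomposes uniquely as $S=\sum_\omega S_\omega$ with $[H,S_\omega]=-\omega S_\omega$, and we set
\[
\mc L^S(f)=\sum_\omega\nu(\omega)\Big(S_\omega^*fS_\omega-\tfrac12\{S_\omega^*S_\omega,f\}\Big).
\]
Let $\mc L_v$ be the sum of $\mc L^S$ over a fixed finite set of Hermitian generators of $\mc M_{\{v\}}$; for qubits we take $X_v,Y_v,Z_v$. The generator of a region $A\subseteq V$ is $\mc L_A=\sum_{v\in A}\mc L_v$, and $\mc L=\mc L_V$. A state $\rho$ evolves to the state $\rho_t$ given by $\tr(\rho_tf)=\tr(\rho\,e^{t\mc L}f)$. The mixing time is
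\[
\tau_{\rm mix}(\varepsilon)=\inf\{t\ge0:\ \tr|\rho_t-\sigma|\le\varepsilon\text{ for all states }\rho\}.
\]
We say that the dynamics has \emph{uniform gap} $\lambda$ if, for every $A\subseteq V$, all nonzero eigenvalues of $-\mc L_A$ are at least $\lambda$. This is the quantum version of having a spectral gap in every volume and under every boundary condition.

Used directly, a constant gap only gives mixing time $O(n)$. For classical spin systems on $\mathbb Z^D$, Stroock and Zegarlinski \cite{SZ92} proved that a uniform gap is equivalent both to strong spatial mixing and to a uniform log-Sobolev inequality, and so it forces mixing time $O(\log n)$. The implication from gap to log-Sobolev inequality is now known for classical systems with bounded marginals on all bounded-degree graphs. A uniform gap implies the \emph{spectral independence} of Anari, Liu and Oveis Gharan \cite{ALO20}, as shown in \cite{AJKPV24}, and spectral independence implies the log-Sobolev inequality by the theorem of Chen, Liu and Vigoda \cite{CLV21}.

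Extending the Stroock--Zegarlinski theory to quantum systems is a long-standing problem (see the introduction of \cite{CSS25}). Kastoryano and Brand\~ao \cite{KB16} proved one part of it: for commuting lattice Hamiltonians, size-independent gaps are equivalent to a strong form of clustering. Progress on the entropic part can be summarized as follows.
\begin{itemize}
\item Kochanowski, Alhambra, Capel and Rouz\'e \cite{KACR24} showed that in one dimension a gap implies decay of relative entropy at a constant rate. In two dimensions, for nearest-neighbor interactions with sufficiently small correlation length, they obtained the rate $\Omega(n^{-1/2})$.
\item Constant rates are known on lattices for special interactions, under high-temperature or Dobrushin--Shlosman conditions. These include nearest-neighbor interactions \cite{CRS20,KACR24}, CSS codes \cite{CSS25,Haah26} and abelian quantum doubles \cite{QD26}. On trees, the high-temperature rate in \cite{KACR24} is $\Omega(1/\log n)$.
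\item For other samplers, which also apply to noncommuting Hamiltonians, constant rates are known in one dimension \cite{CDL26,GGW26} and on lattices at high temperature \cite{CDL26}. Logarithmic mixing is also known under quantum Dobrushin and Dobrushin--Shlosman conditions \cite{BLMT25,RS26}.
\end{itemize}
These results leave open whether a uniform gap alone implies rapid mixing for commuting Hamiltonians, already on $\mathbb Z^2$. We show that it does, on every graph of bounded degree.

\subsection{Our results}

Equip $\mc M$ with the inner product $\langle f,g\rangle=\tr(f^*\sigma^{1/2}g\sigma^{1/2})$ and the associated norm $\|\cdot\|_2$. Each $-\mc L_v$ is then self-adjoint and nonnegative. For a state $\rho$, let
\[
f_\rho=\sigma^{-1/4}\rho^{1/2}\sigma^{-1/4},\qquad D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma).
\]
The \emph{log-Sobolev constant} $\alpha$ of $\mc L$ is the largest number such that $\alpha D(\rho\|\sigma)\le-\langle f_\rho,\mc Lf_\rho\rangle$ for all states $\rho$. It is known (\cite{KT13}; see also Appendix~\ref{app}) that
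\begin{equation}\label{eq:mixing}
D(\rho_t\|\sigma)\le e^{-2\alpha t}D(\rho\|\sigma),\qquad
\tau_{\rm mix}(\varepsilon)\le\frac1{2\alpha}\log\frac{2\kappa n}{\varepsilon^2}.
\end{equation}
The first inequality is equivalent to the modified log-Sobolev inequality studied in most of the works above.

Our main technical theorem is about an \emph{update system}, which is a family of local projections $E_v$ playing the role of heat-bath updates. It has two hypotheses. The first is a bound $C$ on the norm of certain influence operators. The second is a crude lower bound $b^{|K|-1}$ on the gap of each connected region $K$. Both are defined in Section~\ref{sec:si}.

\begin{theorem}\label{thm:main}
Let $\sigma$ be a Gibbs state of a commuting Hamiltonian, and let $(E_v)_{v\in V}$ be an update system for $\sigma$ of degree $\Delta$. Suppose that it is $C$-spectrally independent and $b$-nondegenerate, and put $M=(22\Delta C^2/b)^{C}$. Then $\gap(A)\ge1/M$ for all $A\subseteq V$, and every state $\rho$ satisfies
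\[
D(\rho\|\sigma)\le4M\big(\kappa+\log(6M)\big)\sum_{v\in V}\|f_\rho-E_vf_\rho\|_2^2 .
\]
\end{theorem}

\begin{remark}
This is a noncommutative counterpart of the theorem of \cite{CLV21}. The proof there conditions on the spins outside a region, and then compares entropy with variance for a single conditioned spin. A general commuting Hamiltonian offers no boundary configurations to condition on. Our proof uses no conditional entropies, and the local dimension enters only through an unconditioned estimate (Lemma~\ref{lem:local}).
\end{remark}

A uniform gap implies both hypotheses of Theorem~\ref{thm:main}. This answers the question above.

\begin{theorem}\label{thm:davies}
Let $H$ be any commuting Hamiltonian, and scale time so that $-\mc L_v\le I$ for all $v$. Suppose that the Davies dynamics has uniform gap $\lambda\in(0,1]$. Then
\[
\alpha\ge\frac{\lambda}{4M(\kappa+\log(6M))},\qquad\text{where } M=\big(22\ell^2/\lambda^3\big)^{1/\lambda}.
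\]
In particular $\tau_{\rm mix}(\varepsilon)=O(\log(n/\varepsilon))$, with a constant depending only on $\lambda,\ell,\kappa$.
\end{theorem}

\begin{remark}
The order $\log n$ cannot be improved, even for $H=0$. The hypothesis concerns all subsets of $V$, as in the classical theory on general graphs. We make no claim when only the full generator, or only the generators of boxes, are known to be gapped.
\end{remark}

For stabilizer Hamiltonians, the hypotheses can be checked on a classical spin system. Fix a nonzero joint eigenprojection $\Pi$ of the $g_j$, for instance the projection onto the code space. For a Pauli error $P\in\{I,X,Y,Z\}^V$, let $H(P)$ be the eigenvalue of $H$ on the range of $P\Pi P$. The \emph{error model} is the classical four-state spin system $\mu(P)\propto e^{-\beta H(P)}$. We say that $\mu$ has \emph{gap $\gamma$ under all pinnings} if, whenever some spins are fixed arbitrarily, the heat-bath dynamics updating each remaining spin at rate one has spectral gap at least $\gamma$.

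\begin{theorem}\label{thm:stab}
Let $H$ be a stabilizer Hamiltonian whose error model has gap $\gamma\in(0,1]$ under all pinnings. Then $\alpha\ge c$, where $c>0$ depends only on $\gamma,\ell,J,\beta,\nu$, and so $\tau_{\rm mix}(\varepsilon)=O(\log(n/\varepsilon))$. In particular, this holds if $|J_j|\le1$, each $g_j$ acts on at most $w$ qubits, each qubit is acted on by at most $s$ of the $g_j$, and $\beta s(w-1)<1$.
\end{theorem}

\begin{remark}
Artymowicz \cite{Art26} showed that the low-lying spectrum of the Davies generator of an LDPC code agrees with that of a Glauber dynamics for the error model, and deduced a constant gap for $\beta<1/(4sw)$. That comparison needs no pinnings but, as noted there, it gives only linear mixing time. In contrast with \cite{CSS25}, Theorem~\ref{thm:stab} needs neither a lattice nor the CSS property.
\end{remark}

Classical results at sharp thresholds now transfer to the quantum dynamics. We give one example.

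\begin{theorem}\label{thm:ising}
Let $H=-\sum_{u\sim v}Z_uZ_v-\sum_va_vZ_v$ on a graph of maximum degree $\Delta\ge3$, with $|a_v|\le a$. If $(\Delta-1)\tanh\beta<1$, then $\alpha\ge c$, where $c>0$ depends only on $\Delta,\beta,a,\nu$.
\end{theorem}

\begin{remark}
The theorem controls the entropy of all quantum states, including entangled ones. On diagonal states the Davies dynamics is a classical Glauber dynamics. At zero field this is exponentially slow on random $\Delta$-regular graphs once $(\Delta-1)\tanh\beta>1$ (see \cite{MS13}), so the threshold is sharp.
\end{remark}

\subsection{Concluding remarks and future directions}

For commuting Hamiltonians of bounded degree, our results reduce the log-Sobolev inequality to eigenvalue estimates for a family of projections. Three questions remain. (i) Does a uniform gap also imply the \emph{complete} modified log-Sobolev inequality, in which the system may be entangled with a reference system? (ii) Can the dependence on $1/\lambda$ in Theorem~\ref{thm:davies} be made polynomial? (iii) Is there an analogue for noncommuting Hamiltonians, where local completely positive projections are no longer available?

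\section{Preliminaries}

We write $A+v=A\cup\{v\}$ and $A-v=A\setminus\{v\}$. Adjoints, orthogonality and inequalities between maps on $\mc M$ refer to $\langle\cdot,\cdot\rangle$.

\subsection{Weighted norms}

For $1\le r<\infty$, let $\|f\|_r=\|\sigma^{1/(2r)}f\sigma^{1/(2r)}\|_{S_r}$, where $S_r$ denotes the Schatten norm, and let $\|f\|_\infty$ be the operator norm. By H\"older's inequality, $\|f\|_r$ increases with $r$, and $\|\cdot\|_1$ is dual to $\|\cdot\|_\infty$. A self-adjoint, unital, completely positive map contracts $\|\cdot\|_\infty$. By duality it contracts $\|\cdot\|_1$, and by interpolation it contracts every $\|\cdot\|_r$ (see \cite{Bei13}).

The next fact is the uniform convexity inequality of Ball, Carlen and Lieb for $S_{4/3}$. It applies because $\|\cdot\|_{4/3}$ is a Schatten norm composed with a linear map.

\begin{fact}[{\cite[Theorem~1]{BCL94}}]\label{fact:bcl}
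For all $x,y\in\mc M$,
\[
\tfrac12\big(\|x+y\|_{4/3}^2+\|x-y\|_{4/3}^2\big)\ge\|x\|_{4/3}^2+\tfrac13\|y\|_{4/3}^2 .
\]
\end{fact}

On operators of small support, the weighted norms are comparable.

\begin{lemma}\label{lem:local}
If $f\in\mc M_R$, then $\|f\|_2^2\le e^{\kappa|R|}\|f\|_{4/3}^2$.
\end{lemma}

\begin{proof}
Let $\sigma_0$ be the Gibbs state of the sum of those terms $h_j$ with $R_j\cap R=\emptyset$. The other terms have total norm at most $J|R|$ and all terms commute, so $\sigma^{1/2}\ge e^{-\beta J|R|}\sigma_0^{1/2}$. The quantity $\tr(f^*xfy)$ is monotone in each of $x,y\ge0$. Also, $\sigma_0$ is the maximally mixed state on $R$ tensored with a state on $V\setminus R$. Hence
\[
\|f\|_2^2\ge e^{-2\beta J|R|}\tr(\sigma_0f^*f)\ge e^{-\kappa|R|}\|f\|_\infty^2 .
\]
It follows that $\|f\|_2^2\le\|f\|_\infty\|f\|_1\le e^{\kappa|R|/2}\|f\|_2\|f\|_{4/3}$.
\end{proof}

\subsection{Update systems and spectral independence}\label{sec:si}

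\begin{definition}[Update system]
An \emph{update system of degree $\Delta\ge1$} for $\sigma$ consists of maps $E_v:\mc M\to\mc M$, for $v\in V$, and a graph $G$ on $V$ of maximum degree at most $\Delta$, such that:
\begin{enumerate}
\item each $E_v$ is a unital, completely positive, orthogonal projection;
\item the range $\mc N_v$ of $E_v$ is contained in $\mc M_{V-v}$;
\item $E_u$ and $E_v$ commute whenever $u$ and $v$ are not adjacent in $G$.
\end{enumerate}
\end{definition}

For $A\subseteq V$, let $E_A$ be the orthogonal projection onto $\mc N_A=\bigcap_{v\in A}\mc N_v\subseteq\mc M_{V\setminus A}$, with $E_\emptyset=I$. Put
\[
D_v=I-E_v,\qquad \mc D_A(f)=\sum_{v\in A}\|D_vf\|_2^2 .
\]
We have $E_A=\lim_{t\to\infty}\exp(-t\sum_{v\in A}D_v)$. Thus $E_A$ is unital and completely positive, and it contracts every $\|\cdot\|_r$. If $A\subseteq A'$, then $E_AE_{A'}=E_{A'}E_A=E_{A'}$. If $A$ and $A'$ are disjoint and no edge of $G$ joins them, then $E_AE_{A'}=E_{A'}E_A=E_{A\cup A'}$.

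We write $\gap(A)$ for the largest $\gamma\le1$ such that $\gamma\|f-E_Af\|_2^2\le\mc D_A(f)$ for all $f$. It is positive because $\mc M$ is finite dimensional, and it equals $1$ when $|A|=1$.

\begin{definition}[Spectral independence and nondegeneracy]
The \emph{influence operator} of $A\subseteq V$ is
\[
\Psi_A=\sum_{v\in A}(E_{A-v}-E_A).
\]
For $C\ge1$, the system is \emph{$C$-spectrally independent} if $\Psi_A\le C\cdot I$ for all $A$. For $b\in(0,1]$, it is \emph{$b$-nondegenerate} if $\gap(K)\ge b^{|K|-1}$ for all nonempty $K$ that are connected in $G$.
\end{definition}

Each summand of $\Psi_A$ is an orthogonal projection, and $\Psi_AE_A=0$. For classical heat-bath updates, $\|\Psi_A\|-1$ is the largest eigenvalue of the influence matrix of \cite{ALO20}, maximized over pinnings of $V\setminus A$. The next lemma is the analogue for projections of a result of \cite{AJKPV24}.

\begin{lemma}\label{lem:gap-si}
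If $\gap(A)\ge\gamma$ for all $A$, then the system is $\gamma^{-1}$-spectrally independent and $\gamma$-nondegenerate.
\end{lemma}

\begin{proof}
Nondegeneracy is immediate. Let $y_v=(E_{A-v}-E_A)f$ and $y=\sum_{v\in A}y_v=\Psi_Af$. Then $E_Ay=0$, and $D_uy_v=0$ for distinct $u,v\in A$. Therefore
\[
\gamma\|\Psi_Af\|_2^2\le\sum_{v\in A}\|D_vy_v\|_2^2\le\sum_{v\in A}\|y_v\|_2^2=\langle f,\Psi_Af\rangle .
\]
So $\gamma\Psi_A^2\le\Psi_A$, which gives $\Psi_A\le\gamma^{-1}I$.
\end{proof}

\subsection{Davies generators}

We use the following standard identity, which is checked in Appendix~\ref{app}.

\begin{fact}\label{fact:dirichlet}
For Hermitian $S$, the map $\mc L^S$ is self-adjoint and
\[
-\langle f,\mc L^Sf\rangle=\tfrac12\sum_\omega\nu(\omega)e^{-\beta\omega/2}\,\|[S_\omega,f]\|_2^2 .
\]
\end{fact}

Let $H_v=\sum_{j:\,v\in R_j}h_j$. If $S\in\mc M_{\{v\}}$, then $H-H_v$ commutes with both $S$ and $H_v$, so the $S_\omega$ can be computed with $H_v$ in place of $H$. They therefore lie in the algebra generated by $S$ and $H_v$, which is contained in $\mc M_{B_v}$. At most $d^{2\ell}$ of them are nonzero, and these have $|\omega|\le2J$.

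\begin{lemma}\label{lem:davies-system}
For each $v$, let $\mc S_v$ consist of finitely many Hermitian generators of $\mc M_{\{v\}}$, possibly together with some terms $h_j$ such that $v\in R_j$. Then the maps $E_v=\lim_{t\to\infty}\exp(t\sum_{S\in\mc S_v}\mc L^S)$ form an update system of degree $\ell^2$, and $\mc N_v$ is the commutant of $\{S_\omega:S\in\mc S_v,\ \omega\in\mathbb R\}$.
\end{lemma}

\begin{proof}
The semigroup is unital and completely positive. By Fact~\ref{fact:dirichlet}, it converges to the orthogonal projection onto the stated commutant. An element of this commutant commutes with $\mc M_{\{v\}}$, so it lies in $\mc M_{V-v}$. A term $h_j$ has only the component $\omega=0$, so all the $S_\omega$ lie in $\mc M_{B_v}$. Hence $E_u$ and $E_v$ commute unless $B_u\cap B_v\ne\emptyset$, and for given $v$ this happens for at most $\ell^2$ sites $u$.
\end{proof}

\section{The log-Sobolev inequality via spectral independence}

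In this section, $(E_v)$, $\Delta$, $C$, $b$ and $M$ are as in Theorem~\ref{thm:main}. The proof has three steps. First, we apply $E_A$ to an operator $f$ for a random set $A$, and show that the Dirichlet form of $f$ controls the rate at which norm is lost, even when $A$ contains most sites. Second, we expand $E_Af$ in the Fourier basis of the random set $A$. On average, the coefficient indexed by $S$ has much smaller Dirichlet form outside $S$ than $f$ had, which gives a self-improving inequality between $\|f\|_2$ and $\|f\|_{4/3}$. Third, we pass from norms to entropy by taking tensor powers.

\subsection{Updating a random set}\label{sec:random}

Fix $W\subseteq V$ and $f\in\mc M$ with $\|f\|_2=1$. Let $A\subseteq W$ contain each site of $W$ independently with probability $q$, and let $p=1-q$. Define
\[
\phi(q)=\Ex\|E_Af\|_2^2,\qquad N(q)=-\frac{p\,\phi'(q)}{\phi(q)} .
\]
The function $\phi$ is a polynomial and $\phi(q)\ge p^{|W|}$, so $N$ is smooth on $[0,1)$. For a product measure and a function that is homogeneous of degree $k$, one has $\phi=p^k$ and $N=k$. Thus $N$ measures the effective degree of $E_Af$. We show that it never increases by more than a constant factor.

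\begin{proposition}\label{prop:frequency}
For all $q\in[0,1)$,
\[
N(q)\le M\mc D_W(f)\qquad\text{and}\qquad\phi(q)\ge p^{M\mc D_W(f)} .
\]
\end{proposition}

Let $T_A=\sum_{v\in W\setminus A}(E_A-E_{A+v})$. Differentiating the product measure and using Pythagoras' theorem gives
\begin{equation}\label{eq:first}
\frac{N\phi}{p}=-\phi'=\sum_{v\in W}\Ex\|(E_{A-v}-E_{A+v})f\|_2^2
=\frac1p\,\Ex\langle f,T_Af\rangle=\frac1q\,\Ex\langle f,\Psi_Af\rangle .
\end{equation}
In particular $N\ge0$ and $N(0)=\mc D_W(f)$. The growth of $N$ is governed by
\[
\xi(q)=\Ex\big[\|\Psi_Af\|_2^2-\langle f,\Psi_Af\rangle\big].
\]
The following lemma is a discrete analogue of the monotonicity of Rayleigh quotients under Gaussian convolution, due to Klartag and Putterman \cite{KP23}.

\begin{lemma}\label{lem:monotone}
For $q\in(0,1)$, we have $N'\le p\,\xi/(q^2\phi)$.
\end{lemma}

\begin{proof}
For distinct $u,v\in W$, let $A'=A\setminus\{u,v\}$ and
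\[
x=E_{A'}f,\qquad x_u=E_{A'+u}f,\qquad x_v=E_{A'+v}f,\qquad x_{uv}=E_{A'+u+v}f .
\]
Summing over ordered pairs, we have
\[
\phi''=\sum_{u\ne v}\Ex\big[\|x\|_2^2-\|x_u\|_2^2-\|x_v\|_2^2+\|x_{uv}\|_2^2\big].
\]
Because the projections are nested,
\begin{align*}
\langle x-x_u,x-x_v\rangle&=\|x\|_2^2-\|x_u\|_2^2-\|x_v\|_2^2+\langle x_u,x_v\rangle,\\
\langle x_u-x_{uv},x_v-x_{uv}\rangle&=\langle x_u,x_v\rangle-\|x_{uv}\|_2^2 .
\end{align*}
The summand in $\phi''$ is the first of these inner products minus the second. On the event $u,v\notin A$, the first is an off-diagonal term of $\|T_Af\|_2^2$. On the event $u,v\in A$, the second is an off-diagonal term of $\|\Psi_Af\|_2^2$. These events are independent of $A'$ and have probabilities $p^2$ and $q^2$. Hence
\[
\phi''=\frac1{p^2}\,\Ex\big[\|T_Af\|_2^2-\langle f,T_Af\rangle\big]-\frac{\xi}{q^2}.
\]
By \eqref{eq:first}, $N\phi=\Ex\langle f,T_Af\rangle=\Ex\langle E_Af,T_Af\rangle$. The Cauchy--Schwarz inequality then gives $\Ex\|T_Af\|_2^2\ge N^2\phi$. Therefore $\phi''\ge(N^2-N)\phi/p^2-\xi/q^2$, and
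\[
N'=\frac{N^2-N}{p}-\frac{p\,\phi''}{\phi}\le\frac{p\,\xi}{q^2\phi}.\qedhere
\]
\end{proof}

Spectral independence gives $\Psi_A^2\le C\Psi_A$. By \eqref{eq:first}, $\xi\le(C-1)qN\phi/p$, and so
\begin{equation}\label{eq:large-q}
N'\le\frac{C-1}{q}\,N .
\end{equation}
This is not integrable at $q=0$. For small $q$, however, $A$ splits into small components, and a crude gap on each component is paid for by the exponential tail of its size. This device comes from \cite{CLV21}; Jain, Pham and Vuong \cite{JPV21} used it for the variance without any bound on the marginals. We need the following count.

\begin{fact}[{\cite[Lemma~2.1]{BCKL13}}]\label{fact:animals}
In a graph of maximum degree at most $\Delta$, each vertex lies in at most $(e\Delta)^{j-1}$ connected vertex sets of size $j$.
\end{fact}

\begin{lemma}\label{lem:small-q}
Let $q_0=b/(22\Delta C^2)$. For $0<q\le q_0$, we have $N'\le(4\Delta C^2/b)\,N$.
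\end{lemma}

\begin{proof}
Let $K$ range over the connected components of $G[A]$, and put $y_K=E_{A\setminus K}f$. Then $\Psi_Af=\sum_K\Psi_Ky_K$. The summand indexed by $K$ is annihilated by $E_K$, and all the other summands are fixed by $E_K$. So the summands are orthogonal, and
\[
\xi=\Ex\sum_K\big(\|\Psi_Ky_K\|_2^2-\langle y_K,\Psi_Ky_K\rangle\big).
\]
If $|K|=1$, then $\Psi_K$ is a projection and its term vanishes. If $|K|\ge2$, write $A'=A\setminus K$. The term is then at most
\[
C^2\|y_K-E_Ky_K\|_2^2\le C^2b^{1-|K|}\sum_{v\in K}\|D_vy_K\|_2^2
\le C^2b^{1-|K|}\sum_{v\in K}\|(E_{A'}-E_{A'+v})f\|_2^2 ,
\]
where the last step uses $D_vE_{A'+v}=0$.

The pair $(A,K)$ is determined by $(A',K)$, and the probability of the set $A$ is $(q/p)^{|K|}$ times that of $A'$. We sum over $A'$, over $v\in W\setminus A'$, and over all connected $K\ni v$ with $|K|\ge2$. By Fact~\ref{fact:animals} and \eqref{eq:first},
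\[
\xi\le C^2N\phi\sum_{j\ge2}\Big(\frac{e\Delta}{b}\Big)^{j-1}\Big(\frac qp\Big)^j .
\]
For $q\le q_0$ we have $p\ge21/22$ and $e\Delta q/(bp)\le1/7$, so the sum is at most $\frac76\cdot\frac{e\Delta}{b}\cdot\frac{q^2}{p^2}$. The claim follows from Lemma~\ref{lem:monotone}, since $\frac76\cdot\frac{22}{21}\cdot e<4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frequency}]
By Lemma~\ref{lem:small-q}, $N(q)\le e^{4/22}N(0)\le2N(0)$ for $q\le q_0$. For $q\ge q_0$, \eqref{eq:large-q} gives $N(q)\le(q/q_0)^{C-1}N(q_0)$. In both cases
\[
N(q)\le2q_0^{1-C}N(0)\le q_0^{-C}N(0)=M\mc D_W(f).
\]
The bound on $\phi$ follows by integrating $(\log\phi)'=-N/(1-q)$, starting from $\phi(0)=1$.
\end{proof}

\subsection{A self-improving norm inequality}

Let $A$ be as above, with $q\in(0,1)$. The functions
\[
\chi_S(A)=\prod_{v\in S}\frac{\mathbf 1[v\notin A]-p}{\sqrt{pq}},\qquad S\subseteq W,
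\]
form an orthonormal basis for the scalar functions of $A$. For an $\mc M$-valued function $F$ of $A$, let $\widehat F(S)=\Ex[\chi_SF]$. The following is a biased version of an inequality of Ben-Aroya, Regev and de Wolf \cite{BRW08}, proved by the same induction.

\begin{lemma}\label{lem:fourier}
$\displaystyle\Ex\|F\|_{4/3}^2\ge\sum_{S\subseteq W}3^{-|S|}\|\widehat F(S)\|_{4/3}^2$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:bcl}, the continuous function $t\mapsto\|x+ty\|_{4/3}^2-\frac13t^2\|y\|_{4/3}^2$ is midpoint convex, and hence convex. Write $F=F_0+\chi_{\{v\}}F_1$, where $F_0$ and $F_1$ do not depend on whether $v\in A$. Since $\chi_{\{v\}}$ has mean zero and variance one, Jensen's inequality gives
\[
\Ex\|F\|_{4/3}^2\ge\Ex\|F_0\|_{4/3}^2+\tfrac13\,\Ex\|F_1\|_{4/3}^2 .
\]
Now apply induction on $|W|$ to $F_0$ and $F_1$.
\end{proof}

\begin{proposition}\label{prop:nash}
Let $\Lambda=2M(\kappa+\log(6M))$. For all $W\subseteq V$ and all $f\in\mc M$ with $\|f\|_2=1$,
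\begin{equation}\label{eq:nash}
\|f\|_{4/3}^2\ge\exp\big(-\kappa|V\setminus W|-\Lambda\mc D_W(f)\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $k=\mc D_W(f)$. We first check that \eqref{eq:nash} holds for some finite constant in place of $\Lambda$, which may depend on $n$. Let $\gamma_0=\min_{A\subseteq V}\gap(A)>0$. If $k\le\gamma_0/2$, then Lemma~\ref{lem:local} applied to $E_Wf\in\mc M_{V\setminus W}$ gives
\[
\|f\|_{4/3}^2\ge\|E_Wf\|_{4/3}^2\ge e^{-\kappa|V\setminus W|}(1-k/\gamma_0)\ge e^{-\kappa|V\setminus W|-2k/\gamma_0}.
\]
If $k>\gamma_0/2$, the same lemma gives $\|f\|_{4/3}^2\ge e^{-\kappa n}\ge e^{-2\kappa nk/\gamma_0}$. So there is a least $\Lambda_*\in[0,\infty)$ for which \eqref{eq:nash} holds simultaneously for all $W$ and $f$.

Now fix $W$ and $f$, and choose $p=1/(2M)$. Let $F(A)=E_Af$ and $f_S=\widehat F(S)$, and let $\phi$ and $N$ be as in Section~\ref{sec:random}, evaluated at $q=1-p$. We claim that
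\begin{equation}\label{eq:parseval}
\sum_S\|f_S\|_2^2=\phi,\qquad
\sum_S|S|\,\|f_S\|_2^2=qN\phi,\qquad
\sum_S\mc D_{W\setminus S}(f_S)\le pN\phi .
\end{equation}
The first is Parseval's identity. For the other two, fix $v\in W$ and let $z_v=(E_{A-v}-E_{A+v})f$. In the decomposition $F=F_0+\chi_{\{v\}}F_1$, we have $F_0=E_{A+v}f+pz_v$ and $F_1=\sqrt{pq}\,z_v$. Since $D_vE_{A+v}=0$, Parseval's identity gives
\[
\sum_{S\ni v}\|f_S\|_2^2=pq\,\Ex\|z_v\|_2^2,\qquad
\sum_{S\not\ni v}\|D_vf_S\|_2^2=\Ex\|D_vF_0\|_2^2\le p^2\,\Ex\|z_v\|_2^2 .
\]
Summing over $v$ proves the claim, because $\sum_v\Ex\|z_v\|_2^2=N\phi/p$ by \eqref{eq:first}.

Each $E_A$ contracts $\|\cdot\|_{4/3}$. We apply Lemma~\ref{lem:fourier}, and then the definition of $\Lambda_*$ to each nonzero $f_S$, \emph{with $W\setminus S$ in place of $W$}. This yields
\begin{align*}
\|f\|_{4/3}^2&\ge\sum_S3^{-|S|}\|f_S\|_{4/3}^2\\
&\ge e^{-\kappa|V\setminus W|}\sum_{S:\,f_S\ne0}\|f_S\|_2^2\,
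\exp\Big(-(\kappa+\log3)|S|-\Lambda_*\frac{\mc D_{W\setminus S}(f_S)}{\|f_S\|_2^2}\Big)\\
&\ge e^{-\kappa|V\setminus W|}\,\phi\,\exp\big(-(\kappa+\log3)N-\Lambda_*pN\big).
\end{align*}
The last step is Jensen's inequality for the weights $\|f_S\|_2^2/\phi$, together with \eqref{eq:parseval}. By Proposition~\ref{prop:frequency}, $N\le Mk$ and $\phi\ge(2M)^{-Mk}$. Hence \eqref{eq:nash} holds with the constant $M(\kappa+\log(6M))+\Lambda_*/2$. Since $W$ and $f$ were arbitrary, this constant is at least $\Lambda_*$. As $\Lambda_*$ is finite, we conclude that $\Lambda_*\le\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to replace the ratio of norms by relative entropy. We use tensor powers and typical projections. Chen, Ding and Lu \cite{CDL26} use a tensor-power argument for the related passage from R\'enyi divergence to relative entropy.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
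For the gap, suppose that $\|f\|_2=1$ and $E_Wf=0$. The polynomial $\phi$ then vanishes at $q=1$, so $\phi=O(p)$ as $p\to0$. By Proposition~\ref{prop:frequency}, this forces $M\mc D_W(f)\ge1$. Thus $\gap(W)\ge1/M$.

For the entropy bound, take $m$ noninteracting copies of the system. The Gibbs state is $\sigma_m=\sigma^{\otimes m}$, and $\kappa$ is unchanged. The maps $E_v$, each acting on one copy, form an update system of degree $\Delta$. It is $b$-nondegenerate, since a connected set lies within one copy. If $A$ meets the copies in $A_1,\dots,A_m$, then
\[
\Psi_A=\sum_{i=1}^mE_{A_1}\otimes\dots\otimes\Psi_{A_i}\otimes\dots\otimes E_{A_m}.
\]
The summands are self-adjoint with mutually orthogonal ranges, so $\Psi_A\le C\cdot I$. Therefore Proposition~\ref{prop:nash} holds for the $m$ copies with the same $\Lambda$.

Fix a state $\rho$ and $\delta>0$. Put $s=-\tr\rho\log\rho$ and $u=-\tr\rho\log\sigma$, so that $D(\rho\|\sigma)=u-s$, and let $\rho_m=\rho^{\otimes m}$. Let $P$ be the spectral projection of $\sigma_m$ onto eigenvalues at most $e^{-m(u-\delta)}$. Let $Q$ be the spectral projection of $\rho_m$ onto eigenvalues at least $e^{-m(s+\delta)}$, so that $\tr Q\le e^{m(s+\delta)}$. By the law of large numbers, $\tr\rho_mP$ and $\tr\rho_mQ$ tend to $1$. Define
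\[
f_m=\sigma_m^{-1/4}\,PQ\rho_m^{1/2}P\,\sigma_m^{-1/4}.
\]
Then
\[
\|f_m-f_\rho^{\otimes m}\|_2=\|PQ\rho_m^{1/2}P-\rho_m^{1/2}\|_{S_2}
\le2\sqrt{1-\tr\rho_mP}+\sqrt{1-\tr\rho_mQ}\longrightarrow0 .
\]
Since $\|f_\rho\|_2=1$, we get $\|f_m\|_2\to1$. The sum of all the $D_v$ in the $m$ copies has norm at most $mn$, so its quadratic form at $f_m$ is $m\mc D_V(f_\rho)+o(m)$. On the other hand, H\"older's inequality gives
\[
\|f_m\|_{4/3}=\|\sigma_m^{1/8}PQ\rho_m^{1/2}P\sigma_m^{1/8}\|_{S_{4/3}}
\le\|\sigma_m^{1/8}P\|_\infty^2\,\|Q\|_{S_4}\,\|\rho_m^{1/2}\|_{S_2}
\le e^{-m(u-s-2\delta)/4}.
\]
Apply \eqref{eq:nash} to $f_m/\|f_m\|_2$, with $W$ the set of all $mn$ sites. We obtain
\[
\tfrac m2\big(D(\rho\|\sigma)-2\delta\big)\le\Lambda m\,\mc D_V(f_\rho)+o(m).
\]
Letting $m\to\infty$ and then $\delta\to0$ gives $D(\rho\|\sigma)\le2\Lambda\mc D_V(f_\rho)$, as required.
\end{proof}

\section{Applications}

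\subsection{Proof of Theorem~\ref{thm:davies}}

Let $E_v=\lim_{t\to\infty}e^{t\mc L_v}$. By Lemma~\ref{lem:davies-system}, these maps form an update system of degree $\ell^2$. Since each $-\mc L_v$ is nonnegative, $E_A$ is the projection onto $\ker\mc L_A$. The normalization and the uniform gap give
\[
\lambda D_v\le-\mc L_v\le D_v,\qquad\lambda(I-E_A)\le-\mc L_A\le\sum_{v\in A}D_v .
\]
Thus $\gap(A)\ge\lambda$ for all $A$. By Lemma~\ref{lem:gap-si}, Theorem~\ref{thm:main} applies with $C=1/\lambda$ and $b=\lambda$. The bound on $\alpha$ follows because $\lambda\mc D_V(f)\le-\langle f,\mc Lf\rangle$. The mixing time bound follows from \eqref{eq:mixing}. \qed

\subsection{Proof of Theorem~\ref{thm:stab}}

Apply Lemma~\ref{lem:davies-system}, with $\mc S_v$ consisting of $X_v,Y_v,Z_v$ and all the terms $h_j=-J_jg_j$ acting on $v$. Then $\mc N_A$ consists of the operators that commute with $\mc M_A$ and with every $g_j$ whose support meets $A$. We bound the gaps of this update system and then compare it with $\mc L$. The splitting into sectors and the passage to Pauli errors are as in \cite{Art26}; see also \cite{Tem17}.

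\medskip
\noindent\emph{Step 1: $\gap(A)\ge\gamma$ for all $A$.}
The maps $f\mapsto g_jfg_j$ are commuting self-adjoint unitaries that preserve every $\mc N_B$, so they commute with every $E_B$. It therefore suffices to prove $\gamma\|f-E_Af\|_2^2\le\mc D_A(f)$ on each of their joint eigenspaces $\mc V$. Let $\mc T$ be the set of $j$ such that $g_j$ anticommutes with the elements of $\mc V$. If some $g_j$ with $j\in\mc T$ acts on a site $v\in A$, then $\mc V\perp\mc N_v$. In that case $\mc D_A(f)\ge\|f\|_2^2$, and we are done.

So suppose that no $g_j$ with $j\in\mc T$ acts on $A$. For $f\in\mc V$, we have $\sigma^{1/2}f=f\sigma^{1/2}\theta$, where $\theta=\exp(-\beta\sum_{j\in\mc T}J_jg_j)$. Let $\theta(P)$ be the eigenvalue of $\theta$ on the range of $P\Pi P$. It does not depend on the coordinates of $P$ in $A$. Since $\sum_PP\Pi P$ is a multiple of the identity, $\sigma=\sum_P\mu(P)P\Pi P/\tr\Pi$. Hence
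\[
\|f\|_2^2=\tr(f^*f\sigma\theta)=\sum_P\mu(P)\,\|F(P)\|_{S_2}^2,\qquad\text{where }
F(P)=\sqrt{\frac{\theta(P)}{\tr\Pi}}\;PfP\,\Pi .
\]
So $f\mapsto F$ is an isometry from $\mc V$ into the matrix-valued functions in $L^2(\mu)$. For a Pauli string $Q$ supported in $A$, it sends $QfQ$ to the function $P\mapsto F(QP)$, where products of Pauli strings are taken up to phase. Consequently, for $B\subseteq A$ and $f\in\mc V$, we have $f\in\mc N_B$ exactly when $F$ does not depend on the coordinates in $B$.

The orthogonal projection of $F$ onto such functions is the classical conditional expectation
\[
(\mu_BF)(P)=\sum_Qw_Q(P)F(QP),\qquad w_Q(P)=\frac{\mu(QP)}{\sum_{Q'}\mu(Q'P)},
\]
where $Q$ and $Q'$ range over the Pauli strings supported in $B$. The number $w_Q(P)$ depends only on the eigenvalues of the $g_j$ on the range of $P\Pi P$. It is therefore the eigenvalue there of an operator $W_Q$ that is a function of the $g_j$. It follows that $\mu_BF$ is the image of $\sum_QQfQ\,W_Q\in\mc V$. This operator is then the point of $\mc V\cap\mc N_B$ nearest to $f$, so it equals $E_Bf$.

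The isometry thus carries $E_B$ to $\mu_B$ for every $B\subseteq A$. The desired inequality becomes
\[
\gamma\|F-\mu_AF\|_{L^2(\mu)}^2\le\sum_{v\in A}\|F-\mu_{\{v\}}F\|_{L^2(\mu)}^2 .
\]
This is the assumed classical gap, applied to each matrix entry and averaged over pinnings of $V\setminus A$.

\medskip
\noindent\emph{Step 2: comparison with $\mc L$.}
The average of $QfQ$ over all Pauli strings $Q$ supported in $B_v$ lies in $\mc M_{V\setminus B_v}\subseteq\mc N_v$. Hence $\|D_vf\|_2\le\max_Q\|f-QfQ\|_2$. Order the sites of $B_v$ and write $Q=\prod_uQ_u$. Then
\[
f-QfQ=Q[Q,f]=\sum_{u\in B_v}Q_{\ge u}\,[Q_u,f]\,Q_{>u},
\]
where $Q_{\ge u}$ and $Q_{>u}$ are the corresponding partial products. For a unitary $U\in\mc M_{B_v}$, commutativity of the terms gives $\|\sigma^{\pm1/4}U\sigma^{\mp1/4}\|_\infty\le e^{\beta J\ell/2}$. So left or right multiplication by $U$ increases $\|\cdot\|_2$ by at most this factor, and
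\[
\|D_vf\|_2\le e^{\beta J\ell}\sum_{u\in B_v}\ \max_{S\in\{X_u,Y_u,Z_u\}}\|[S,f]\|_2 .
\]
Let $\nu_0=\min_{|\omega|\le2J}\nu(\omega)e^{-\beta\omega/2}>0$. For $S\in\{X_u,Y_u,Z_u\}$, the Cauchy--Schwarz inequality and Fact~\ref{fact:dirichlet} give
\[
\|[S,f]\|_2^2\le4^\ell\sum_\omega\|[S_\omega,f]\|_2^2\le\frac{2\cdot4^\ell}{\nu_0}\,\langle f,-\mc L_uf\rangle .
\]
Each site lies in at most $\ell$ of the sets $B_v$. Therefore
\[
\mc D_V(f)\le2\ell^24^\ell e^{2\beta J\ell}\nu_0^{-1}\,\langle f,-\mc Lf\rangle .
\]
By Step 1 and Lemma~\ref{lem:gap-si}, Theorem~\ref{thm:main} applies with $C=1/\gamma$, $b=\gamma$ and $\Delta=\ell^2$. Together with the last display, it gives the bound on $\alpha$.

\medskip
\noindent\emph{Step 3: the explicit range.}
Let $m_{uv}$ be the number of $g_j$ acting on both $u$ and $v$. Changing the error at $u$ changes the conditional log-weights at $v$ by a function of oscillation at most $4\beta m_{uv}$. The conditional law at $v$ therefore changes by at most $\tanh(\beta m_{uv})\le\beta m_{uv}$ in total variation. Since $\sum_{v\ne u}m_{uv}\le s(w-1)$, path coupling contracts the Hamming distance at rate $1-\beta s(w-1)$ under every pinning. This rate is a lower bound on the spectral gap \cite[Theorem~13.1]{LP17}. \qed

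\subsection{Proof of Theorem~\ref{thm:ising}}

Take $\Pi$ to be the joint eigenprojection whose range contains $|0\cdots0\rangle$, and write $P_v=X^{x_v}Z^{z_v}$ up to phase. Under $\mu$, the spins $(-1)^{x_v}$ follow the classical Ising measure, and the $z_v$ are independent uniform bits. Mossel and Sly \cite[Theorem~1]{MS13} proved that if $(\Delta-1)\tanh\beta<1$, then the continuous-time Glauber dynamics of the ferromagnetic Ising model has gap at least some $\gamma_0(\Delta,\beta)\in(0,1]$, on every graph of maximum degree at most $\Delta$ and for arbitrary external fields. Pinning only deletes vertices and changes fields, so the same bound holds under all pinnings.

Variance is subadditive over the independent variables $x$ and $(z_v)_v$. Moreover, the Dirichlet form of a joint update of $(x_v,z_v)$ dominates that of an update of either coordinate. Hence $\mu$ has gap at least $(1+1/\gamma_0)^{-1}$ under all pinnings, and Theorem~\ref{thm:stab} applies. \qed

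\appendix
\section{Proof of Fact~\ref{fact:dirichlet} and of \eqref{eq:mixing}}\label{app}

These computations are standard (cf.~\cite{KT13,KB16}). We include them to fix the normalization.

The map $f\mapsto\psi=\sigma^{1/4}f\sigma^{1/4}$ is an isometry onto the Hilbert--Schmidt space. We have $\sigma^tS_\omega=e^{t\beta\omega}S_\omega\sigma^t$, so in the variable $\psi$ the map $-\mc L^S$ becomes
\begin{equation}\label{eq:hs}
\psi\longmapsto\sum_\omega\nu(\omega)\Big(\tfrac12\{S_\omega^*S_\omega,\psi\}-e^{-\beta\omega/2}S_\omega^*\psi S_\omega\Big).
\end{equation}
Likewise, $f\mapsto[S_\omega,f]$ becomes $\delta_\omega\psi=e^{\beta\omega/4}S_\omega\psi-e^{-\beta\omega/4}\psi S_\omega$, and
\[
\delta_\omega^*\delta_\omega\psi=e^{\beta\omega/2}S_\omega^*S_\omega\psi+e^{-\beta\omega/2}\psi S_\omega S_\omega^*-S_\omega^*\psi S_\omega-S_\omega\psi S_\omega^* .
\]
Since $S_\omega^*=S_{-\omega}$ and $\nu(\omega)e^{-\beta\omega/2}$ is even, \eqref{eq:hs} equals $\frac12\sum_\omega\nu(\omega)e^{-\beta\omega/2}\delta_\omega^*\delta_\omega$. This proves Fact~\ref{fact:dirichlet}.

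Next, let $\rho=\sum_ir_i|i\rangle\langle i|$ have full rank. We use \eqref{eq:hs} for the first line below, and $\mc L^S(H)=-\sum_\omega\nu(\omega)\,\omega\,S_\omega^*S_\omega$ for the second:
\begin{align*}
-\langle f_\rho,\mc Lf_\rho\rangle&=\sum_{S,\omega,i,j}\nu(\omega)\,|\langle i|S_\omega|j\rangle|^2\Big(r_j-\sqrt{e^{-\beta\omega}r_ir_j}\Big),\\
-\frac{d}{dt}\Big|_{t=0}D(\rho_t\|\sigma)&=\sum_{S,\omega,i,j}\nu(\omega)\,|\langle i|S_\omega|j\rangle|^2\;r_j\log\frac{r_j}{e^{-\beta\omega}r_i}.
\end{align*}
Since $x\log(x/y)\ge2(x-\sqrt{xy})$ for $x,y>0$, the second line is at least twice the first, and hence at least $2\alpha D(\rho\|\sigma)$. The state $\rho_t$ keeps full rank, so integrating gives the first inequality in \eqref{eq:mixing}. It extends to all states by continuity. The second follows from $D(\rho\|\sigma)\le\kappa n$ and Pinsker's inequality $(\tr|\rho_t-\sigma|)^2\le2D(\rho_t\|\sigma)$.

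\begin{thebibliography}{99}

\bibitem{AJKPV24} N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. In \emph{SODA}, 2024.

\bibitem{ALO20} N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. In \emph{FOCS}, 2020.

\bibitem{Art26} A. Artymowicz. Classical comparison theorem for Davies Lindbladians of qLDPC codes. arXiv:2612.40063, 2026.

\bibitem{BLMT25} A. Bakshi, A. Liu, A. Moitra and E. Tang. A Dobrushin condition for quantum Markov chains: rapid mixing and conditional mutual information at high temperature. Preprint, 2025.

\bibitem{BCL94} K. Ball, E. A. Carlen and E. H. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.}, 115:463--482, 1994.

\bibitem{Bei13} S. Beigi. Sandwiched R\'enyi divergence satisfies data processing inequality. \emph{J. Math. Phys.}, 54, 2013.

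\bibitem{BRW08} A. Ben-Aroya, O. Regev and R. de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. In \emph{FOCS}, 2008.

\bibitem{BCKL13} C. Borgs, J. Chayes, J. Kahn and L. Lov\'asz. Left and right convergence of graphs with bounded degree. \emph{Random Structures Algorithms}, 42, 2013.

\bibitem{CRS20} \'A. Capel, C. Rouz\'e and D. Stilck Fran\c{c}a. The modified logarithmic Sobolev inequality for quantum spin systems: classical and commuting nearest neighbour interactions. arXiv:2009.11817, 2020.

\bibitem{CDL26} H. Chen, Z. Ding and J. Lu. Size-independent logarithmic Sobolev inequalities for quantum Gibbs samplers. arXiv:2610.31571, 2026.

\bibitem{CLV21} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. In \emph{STOC}, 2021.

\bibitem{Dav74} E. B. Davies. Markovian master equations. \emph{Comm. Math. Phys.}, 39, 1974.

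\bibitem{GGW26} L. Gao, J. Guo and S. Wang. Complete modified logarithmic Sobolev inequalities for one-dimensional quantum spin chain. arXiv:2610.28600, 2026.

\bibitem{JPV21} V. Jain, H. T. Pham and T. D. Vuong. Spectral independence, coupling with the stationary distribution, and the spectral gap of the Glauber dynamics. arXiv preprint, 2021.

\bibitem{KB16} M. J. Kastoryano and F. G. S. L. Brand\~ao. Quantum Gibbs samplers: the commuting case. \emph{Comm. Math. Phys.}, 344, 2016.

\bibitem{KT13} M. J. Kastoryano and K. Temme. Quantum logarithmic Sobolev inequalities and rapid mixing. \emph{J. Math. Phys.}, 54, 2013.

\bibitem{KP23} B. Klartag and E. Putterman. Spectral monotonicity under Gaussian convolution. \emph{Ann. Fac. Sci. Toulouse Math.}, 32, 2023.

\bibitem{KACR24} J. Kochanowski, \'A. M. Alhambra, \'A. Capel and C. Rouz\'e. Rapid thermalization of dissipative many-body dynamics of commuting Hamiltonians. arXiv:2404.16780, 2024.

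\bibitem{LP17} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. Second edition, AMS, 2017.

\bibitem{MS13} E. Mossel and A. Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.}, 41, 2013.

\bibitem{RS26} C. Rouz\'e and D. Stilck Fran\c{c}a. Rapid mixing of Gibbs samplers via quantum Dobrushin--Shlosman conditions. arXiv:2610.03578, 2026.

\bibitem{Haah26} S. Stengele, L. Caha, \'A. Capel and S. Warzel. Haah's 3D cubic code thermalizes rapidly. arXiv:2609.39959, 2026.

\bibitem{CSS25} S. Stengele, \'A. Capel, L. Gao, A. Lucia, D. P\'erez-Garc\'ia, A. P\'erez-Hern\'andez, C. Rouz\'e and S. Warzel. Modified logarithmic Sobolev inequalities for CSS codes. arXiv:2510.03090, 2025.

\bibitem{QD26} S. Stengele, \'A. Capel, L. Gao, A. Lucia, D. P\'erez-Garc\'ia, A. P\'erez-Hern\'andez, C. Rouz\'e and S. Warzel. Modified logarithmic Sobolev inequalities for Abelian quantum double models. arXiv:2605.19640, 2026.

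\bibitem{SZ92} D. W. Stroock and B. Zegarlinski. The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Comm. Math. Phys.}, 149, 1992.

\bibitem{Tem17} K. Temme. Thermalization time bounds for Pauli stabilizer Hamiltonians. \emph{Comm. Math. Phys.}, 350, 2017.

\end{thebibliography}
\end{document}
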